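# Linear periodicity, the image of the f-invariant, and the size of the stable stems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Frobenius lifting theorem for filtered ring spectra and draw three consequences. For p ≥ 7, p times every class on the Adams–Novikov 2-line is represented by a framed manifold. At odd primes, the Hopkins–Smith periodicity theorem holds with a linear bound on the period. At odd primes, the average p-rank of the first t stable stems grows faster than every power of log t.

## 1. Introduction

Throughout, p is odd, q = 2p−2, and everything is p-local. We write ⊗ for the smash product, X/p = X⊗S/p, and Ext² for the 2-line of the Adams–Novikov E₂-term of the sphere S.

Laures's f-invariant [La], whose geometry is the subject of von Bodecker's thesis [vB], is the composite
$$\pi_{2k}S\longrightarrow \mathrm{Ext}^{2,2k+2}\hookrightarrow \underline{\underline D}_{k+1}\otimes\mathbb Q/\mathbb Z .$$
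Asking which values it takes on framed manifolds is therefore asking which classes of Ext² are permanent cycles. For the e-invariant the answer is classical: all of Ext¹ survives.

### Previous results

Put $a_0=1$ and $a_n=p^n+p^{n-1}-1$. By Miller–Ravenel–Wilson [MRW, Theorem 2.6], Ext² is a direct sum of cyclic groups. The generators $\beta_{sp^n/j,i+1}$ have order $p^{i+1}$, and their indices satisfy $p\nmid s$ and $p^i\mid j\le a_{n-i}$. For p ≥ 5 the following is known.

- Toda and Ravenel showed that $\beta_{p^n/p^n}$ does not survive for n ≥ 1 [Ra, §6.4].
- Smith [Sm] realized $\beta_s$. Oka [O1, O2] realized $\beta_{sp^n/j}$ for $j\le 2^{n-1}(p-1)$, and for $j\le 2^{n-1}p$ when s ≥ 2.
- For n = 2, Shimomura [Sh] and Hong–Wang [HW] extended the range to $j\le p^2-1$.

Oka's range covers a proportion of order $(2/p)^n$ of the possible values of j. Lin [Li] asserts the range $j<p^n$, starting from the survival of $h_0h_{n+1}$ in the Adams spectral sequence. The Cohen–Goerss proof of that survival has a gap (see [Mi]), and the later papers [Sh, HW] treat the range as open. We do not use it.

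### New results

For $\xi\in MU_n$, call a self-map of a finite spectrum X a *ξ-map* if its Hurewicz image in $MU_n\mathrm{End}(X)$ is ξ·1. Such a map induces multiplication by ξ on $MU_*X$.

**Theorem A.** *Let p ≥ 5. There is a function λ with*
$$\lambda(m)=\Big(1-\tfrac1p-o(1)\Big)p^m,\qquad \lambda(m)\ge (p-3.02)\,p^{m-1}-2p^2+4p-8,$$
*and with the following property. If a, m ≥ 1, $1\le j\le\lambda(m)$ and $p^{a-1}\mid j$, then there is a four-cell spectrum with BP-homology $BP_*/(p^a,v_1^j)$ that has a $v_2^{p^{m+a-1}}$-map. In particular, $\beta_{sp^m/j}$ is a permanent cycle for all s ≥ 1 and $j\le\lambda(m)$.*

So the surviving proportion is at least $(p-1)/(p+1)-o(1)$.

**Theorem B.** *For p ≥ 7, every element of p·Ext² is a permanent cycle. For p = 5, every element of 25·Ext² is.*

By Toda's differential, the cokernel of $\pi_{\mathrm{even}>0}S\to \mathrm{Ext}^2$ thus has exponent exactly p when p ≥ 7.

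The method works at all heights. The *V-length* of X is defined in §4. It is at most ℓ if X has a filtration with ℓ layers of the form V⊗W.

**Theorem C.** *Let V be finite of type h ≥ 1. There is a constant C such that every finite X with V-length at most ℓ and $p^a\cdot\mathrm{id}_X=0$ has a $v_h^{p^k}$-map whenever $p^k\ge Cp^a\ell$.*

Hopkins and Smith [HS] prove existence without a bound. The examples $S/(p,v_1^\ell)$ show, already in BP-homology, that linear growth in ℓ is optimal.

**Theorem D.** *For every h and all sufficiently large t,*
$$\frac1t\sum_{d\le t}\dim_{\mathbb F_p}(\pi_dS\otimes\mathbb F_p)\ \ge\ (\log t)^h .$$

Burklund [B1] recorded that the best known lower bound for this average was a constant, and posed the challenge of beating it. Burklund, Carmeli, Hahn, Levy, Schlank and Yanovski have since announced unboundedness, using the failure of the telescope conjecture [BHLS]. To my knowledge, their announced growth is of order log log t.

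We do not decide the individual generators with $\lambda(n)<j\le a_n$, such as $\beta_{p^n/p^n-1}$.

The key step is Theorem 2.1. Its use of James–Hopf maps and Thom spectra goes back to Mahowald and to [DHS, §3]. The filtered rings of §3 follow ideas of [GIKR] and [B2].

**Conventions.** "Ring" means E₁-ring unless stated otherwise. If U has a unit S → U, then $y\in\pi_nU$ *has Hurewicz image ξ* if it maps to $\xi\cdot1\in MU_nU$. Unital maps preserve this property. In §§2–3 we fix m ≥ 1 and put
$$N=p^m,\qquad r=p^m-p^{m-1}+1 .$$

## 2. Frobenius lifting

In a commutative $\mathbb F_p[\tau]$-algebra, the class of x modulo τ determines $x^N$ modulo $\tau^N$. Over the sphere, most of this remains true.

**Theorem 2.1.** *Let A be an $E_\infty$-algebra over $S[\tau]=\Sigma^\infty_+\mathbb N$, and let $x\in\pi_n(A/\tau)$ with n > 0 even. Then the image of $x^N$ in $\pi_{nN}(A/\tau\otimes S/p)$ lifts to $\pi_{nN}(A/\tau^r\otimes S/p)$.*

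*Proof.* Put $k=p^{m-1}$.

*Step 1: reduction to a Thom module.* The modules $B_i=\tau^{-i}A$, for i ≥ 0, form an increasingly filtered $E_\infty$-A-algebra. The projection $B_N/B_{k-1}\to B_N/B_{N-1}$ is the reduction $A/\tau^r\to A/\tau$.

View x as a map $\Sigma^nA\to B_1/B_0$, and let Y be its pullback along $B_1\to B_1/B_0$. Then Y maps to $B_1$ under A, and Y is the cofibre of an element of $\pi_{n-1}A=\pi_nBGL_1A$. So Y is the Thom module of a pointed map $S^n\to BGL_1A$.

Extend this map multiplicatively over the James construction $J=\Omega S^{n+1}$. Let $T_i$ be the Thom module over the i-th James stage $J_i$.

The filtered space $J_\bullet$ is the free filtered monoid on the unital object $(*\to S^n)$. The Thom functor is monoidal and preserves colimits [AB]. Hence $T_\bullet$ is the free filtered A-algebra on the unital object (A → Y), and we obtain a map of filtered algebras $T_\bullet\to B_\bullet$.

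The associated graded of $T_\bullet$ is free on one class t of degree n, and t maps to x. It therefore suffices to lift a unit multiple of
$$t^N\in\pi_{nN}(T_N/T_{N-1}\otimes S/p)\quad\text{to}\quad \pi_{nN}(T_N/T_{k-1}\otimes S/p).$$
The $T_i$ are base changes of Thom modules over $\tau_{\ge0}A$, so for this purpose we may assume A is connective.

*Step 2: the James–Hopf fibration.* Since n is even and k is a power of p, there is a p-local fibre sequence (Toda; see [DHS, §3])
$$J_{k-1}\longrightarrow J\xrightarrow{\ H\ }\Omega S^{nk+1}.$$
Put $W=\Omega^2S^{nk+1}$. The sequence gives a map of pairs $(CW,W)\to(J,J_{k-1})$ whose composite with H is the evaluation $\Sigma W\to\Omega S^{nk+1}$. Localizing these simply connected spaces does not change their p-local Thom modules. The local system is trivial on the cone CW, so we get a map
$$\theta:A\otimes\Sigma W\to T_\infty/T_{k-1}.$$

The weight p Snaith summand of $\Sigma^\infty W$ is a mod p Moore spectrum with cells in dimensions nN−2 and nN−1. Its top homology class suspends to the p-th power of the generator of $H_*(\Omega S^{nk+1};\mathbb F_p)$ [Sn; CLM, III].

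Hence there is a class $u\in\pi_{nN}(\Sigma^\infty\Sigma W\otimes S/p)$ with nonzero image in $H_{nN}(\Omega S^{nk+1};\mathbb F_p)$. Its image c in $H_{nN}(J,J_{k-1};\mathbb F_p)=\mathbb F_p$ is then nonzero too.

Since $T_\infty/T_N$ is n(N+1)-connective, $\theta(1\otimes u)$ lifts to $T_N/T_{k-1}\otimes S/p$. Its image in
$$\pi_{nN}(T_N/T_{N-1}\otimes S/p)=(\pi_0A/p)\,t^N$$
can be computed after base change to $H\pi_0A$. There the local system is trivial, because J is simply connected. So the image is $c\,t^N$. ∎

We need a lift that is compatible with ring maps.

**Corollary 2.2.** *Let $F^*R$ be a decreasingly filtered $E_\infty$-ring, and let $x\in\pi_n(F^n/F^{n+1})$ with n > 0 even. Then $x^N$ has a lift*
$$y\in\pi_{nN}(F^{nN}/F^{nN+r}\otimes S/p)$$
*with the following property. If φ: R → R′ is a map of filtered $E_\infty$-rings and $\xi\in\pi_nF^nR'$ lifts φ(x), then φ(y) is the image of $\xi^N$.*

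*Proof.* Let $S^n(i)$ be the filtered spectrum corepresenting $\pi_nF^i$. Let C be the fibre of $S^n(n)\to S^n(n+1)$. Then C corepresents $\pi_n(F^n/F^{n+1})$, and restriction along $C\to S^n(n)$ is reduction modulo $F^{n+1}$.

The free filtered $E_\infty$-ring on C is the sum $\bigoplus_iD_iC$ of extended powers. Apply Theorem 2.1 to its Rees algebra $\bigoplus_{i,j}F^jD_iC$ and the tautological class. Projecting to the summand (i, j) = (N, nN) gives
$$u\in\pi_{nN}\big((F^{nN}/F^{nN+r})D_NC\otimes S/p\big),$$
which lifts the N-th power of the tautological class. Let y be the image of u under the map $D_NC\to R$ defined by x.

Given ξ, the composite $D_NC\to R'$ factors through $D_N(S^n(n))=(D_NS^n)(nN)$. This object has $F^{nN+1}=0$. So u maps to the N-th power of its generator, and thence to $\xi^N$. ∎

## 3. Lifting in Adams towers

For a ring Q, write $I=I_Q$ for the fibre of S → Q, and put $I^\ell=I^{\otimes\ell}$. Then $S/I^\ell=\mathrm{Tot}_{\ell-1}Q^{\otimes\bullet+1}$ [MNN, §2].

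**Proposition 3.1.** *Let Q = E⊗P, where E is a finite ring and P is an $E_\infty$-ring. Let $x\in\pi_nQ$, with n > 0 even, have Hurewicz image ξ and satisfy x⊗1 = 1⊗x in $\pi_n(Q\otimes Q)$. Then $x^N\in\pi_{nN}(Q/p)$ lifts to a class*
$$y\in\pi_{nN}(S/I^r\otimes S/p)$$
*with Hurewicz image $\xi^N$.*

*Proof.* For an $E_\infty$-ring A, put
$$F^iA=\mathrm{Tot}\ \tau_{\ge i}(A\otimes Q^{\otimes\bullet+1}).$$
We first show that $F^*A$ is a filtered $E_\infty$-ring, naturally in A, although Q need not be commutative.

Give the category of all functors from finite spectra to filtered spectra the Day convolution. Its commutative algebras are the lax symmetric monoidal functors [Gl]. One of them is
$$Z(Y)=\mathrm{Tot}\ \tau_{\ge *}(A\otimes Y\otimes P^{\otimes\bullet+1}).$$
The functor $\hat E$ corepresented by the dual of E is a dualizable algebra, and $(\hat E\otimes Z)(Y)=Z(E\otimes Y)$.

For a dualizable algebra, $\mathrm{Tot}(\hat E^{\otimes\bullet+1}\otimes Z)$ is the Bousfield localization of Z at $\hat E$ [MNN, §2]. This localization preserves commutative algebras. Its value at S is $F^*A$, by passage to the diagonal of a bicosimplicial object. This proves the claim. It also shows that $\tau_{\ge*}A\to F^*A$ is an $E_\infty$-map and that $F^*A\to\tau_{\ge*}(A\otimes Q)$ is a ring map.

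Now $\pi_n(F^nA/F^{n+1}A)$ is the equalizer of the two maps $\pi_n(A\otimes Q)\to\pi_n(A\otimes Q\otimes Q)$. So x defines a class for A = S. Its image for A = MU is the reduction of $\xi\in\pi_n\tau_{\ge n}MU$.

Put d = nN. Corollary 2.2 gives a lift of $x^N$ to $\pi_d(F^dS/F^{d+r}S\otimes S/p)$ whose image for A = MU is $\xi^N$.

Finally, consider the natural maps
$$F^dA/F^{d+r}A\longrightarrow \mathrm{Tot}_{r-1}\,\tau_{<d+r}(A\otimes Q^{\otimes\bullet+1})\longleftarrow A\otimes S/I^r .$$
The fibre of the second map is $\mathrm{Tot}_{r-1}$ of a (d+r)-connective cosimplicial spectrum, so it is (d+1)-connective. The second map is therefore an isomorphism on $\pi_d(-\otimes S/p)$. Transporting our class for A = S gives y. Naturality in A identifies its Hurewicz image. ∎

## 4. Length, and lifting along powers of p

Say that X has *Q-length* at most ℓ if $I^\ell\otimes X\to X$ is null. Equivalently, $X\to S/I^\ell\otimes X$ has a retraction. For a finite spectrum V, *V-length* means End(V)-length. We use three elementary facts.

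**(L1)** Retracts of Q-modules have length at most 1. Length is subadditive in cofibre sequences. It does not increase on passing to a retract or tensoring with a spectrum. The spectrum $S/I^\ell$ has a filtration with ℓ layers $Q\otimes I^i$.

**(L2)** If X has Q-length at most ℓ and X′ has Q′-length at most ℓ′, then X⊗X′ has (Q⊗Q′)-length at most ℓ+ℓ′−1. To see this, use the total filtration of $S/I_Q^\ell\otimes S/I_{Q'}^{\ell'}$.

**(L3)** If a unital spectrum U has length at most ℓ, its unit extends over $S/I^\ell$. If also $p\cdot\mathrm{id}_U=0$, its unit extends over $S/I^\ell\otimes S/p$.

**Lemma 4.1.** *For Z of length at most ℓ, choose a retraction $S/I^\ell\otimes Z\to Z$, and let $\rho_Z:S/I^{2\ell}\otimes Z\to Z$ be the induced map. Up to homotopy, $\rho_Z$ is independent of the choice and natural for maps between spectra of length at most ℓ.*

*Proof.* Given a map Z → Z′ and two retractions, the two resulting maps $S/I^\ell\otimes Z\to Z'$ agree on Z. So their difference factors through $\Sigma I^\ell\otimes Z$. Every map W → Z′ vanishes on $I^\ell\otimes W$. Hence the difference vanishes on $\Sigma I^{2\ell}\otimes Z$, and so on $S/I^{2\ell}\otimes Z$. ∎

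In particular $\rho_{Z\otimes W}=\rho_Z\otimes1$. If Z is a Q-module, then $\rho_Z$ is the action through $S/I^{2\ell}\to Q$.

**Lemma 4.2.** *Let E be a ring with p = 0 in $\pi_0E$. Let $f\in\pi_nE$, with n even, have Hurewicz image ξ. Suppose $(f\otimes1-1\otimes f)^{p-1}=0$ in $\pi_*(E\otimes E)$. Then for every a ≥ 1, some class in $\pi_*(S/I_E^a)$ has Hurewicz image $\xi^{p^{a-1}}$. Consequently every finite spectrum of E-length at most a has a $\xi^{p^{a-1}}$-map.*

*Proof.* Define rings $B_0=MU$ and
$$B_{b+1}=B_b\times_{B_b\otimes E}E.$$
By induction, the fibre of $S\to B_b$ is $I_{MU}\otimes I_E^b$. Thus $B_a\simeq MU\times_{MU\otimes S/I_E^a}S/I_E^a$, compatibly with the projections to MU. It suffices to lift $\xi^{p^{a-1}}$ to $\pi_*B_a$.

By hypothesis there is $y_1\in\pi_nB_1$ with components (ξ, f). Suppose $y_b\in\pi_*B_b$ has components (u, g), where $g=f^{p^{b-1}}$. Put $\Delta=y_b\otimes1-1\otimes g$, a homotopy class of the ring
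$$B_b\otimes E=(B_{b-1}\otimes E)\times_{B_{b-1}\otimes E\otimes E}(E\otimes E).$$
The first projection of Δ is u⊗1 − 1⊗g = 0. Its second projection is $(f\otimes1-1\otimes f)^{p^{b-1}}$. So the second projection of $\Delta^{p-1}$ is zero.

In a pullback of rings, the kernels of the two projections on homotopy annihilate each other. Indeed, the pullback acts on the fibre of the first projection through the second projection. Hence $\Delta^p=0$.

The classes $y_b\otimes1$ and 1⊗g commute, and p = 0. Therefore $y_b^p\otimes1=1\otimes g^p$, and there is a class $y_{b+1}$ with components $(y_b^p,g^p)$. The class $y_a$ is the required lift.

The last assertion follows from (L3), applied to the endomorphism ring of the finite spectrum. ∎

## 5. Linear periodicity

**Lemma 5.1.** *A finite spectrum V of type h ≥ 1 has a $v_h^e$-map v, with e a power of p, such that v⊗1 = 1⊗v.*

*Proof.* This is a standard consequence of [HS]. Choose a self-map w that induces $v_h^{p^c}$ on $K(h)_*V$ and zero on $K(i)_*V$ for h < i ≤ ∞. The class $w-v_h^{p^c}\in\pi_*(MU\otimes\mathrm{End}\,V)$ vanishes in every Morava K-theory. So it is nilpotent.

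In a ring killed by a power of p, commuting elements with nilpotent difference have equal $p^i$-th powers for large i. Hence some p-power iterate v of w is a $v_h^e$-map.

Then v⊗1 − 1⊗v has zero MU-Hurewicz image, so it is nilpotent. A further p-power iterate has both properties. ∎

Fix such V and v, and put Q = End(V). Let N ≥ 3ℓ be a power of p, so that N − N/p + 1 ≥ 2ℓ. Proposition 3.1, with P = S, gives a class $y\in\pi_*(S/I^{2\ell}\otimes S/p)$ that lifts $v^N$ and has Hurewicz image $v_h^{eN}$.

Let μ be a unital multiplication on S/p. For Z of V-length at most ℓ, define
$$f_Z:\ \Sigma^{N|v|}Z/p\xrightarrow{\ y\ }(S/I^{2\ell}\otimes Z)\otimes(S/p\otimes S/p)\xrightarrow{\rho_Z\otimes\mu}Z/p .$$

**Proposition 5.2.** *Let Z be finite of V-length at most ℓ. Then:*

1. *$f_Z$ is a $v_h^{eN}$-map;*
2. *$(f_Z\otimes1-1\otimes f_Z)^2=0$;*
3. *for k ≥ 1, the cofibre of $f_Z^k$ has (V/v)-length at most (k+ℓ)N.*

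*Proof.* (1) The map $f_Z$ is the image of y under a unital map to End(Z/p).

(2) By Lemma 4.1, $\rho_Z\otimes1$ and $1\otimes\rho_Z$ define the same map $\rho:S/I^{2\ell}\to\mathrm{End}(Z\otimes Z)$. So $f_Z\otimes1$ and $1\otimes f_Z$ are the images of y under $\rho\otimes u_1$ and $\rho\otimes u_2$, for two unital maps $u_i:S/p\to\mathrm{End}(S/p\otimes S/p)$.

We have $u_1-u_2=\epsilon\delta$, where $\delta:S/p\to S^1$ is the pinch map and $\epsilon\in\pi_1\mathrm{End}(S/p\otimes S/p)$. The difference in (2) is therefore $\pm\rho(\delta y)\otimes\epsilon$.

Now ρ(δy) = c⊗1 = 1⊗c for a class $c\in\pi_*\mathrm{End}(Z)$ of odd degree. So ρ(δy) anticommutes with itself, and its square is zero.

(3) Put $A=S/I^\ell$. By Lemma 4.1, $f_Z$ is a homotopy retract of $f_A\otimes1_Z$. The induced maps on the cofibres of the k-th iterates compose to an equivalence. So it suffices to treat Z = A.

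Filter A by $0=A_0\to\dots\to A_\ell=A$, with layers of the form $L=Q\otimes I^i$. As a diagram, $A_\bullet$ is an ℓ-fold extension of diagrams of Q-modules. Hence $I^\ell\otimes A_\bullet\to A_\bullet$ is null as a map of diagrams, and we may choose the retraction as a map of diagrams.

This gives a self-map f of the filtered spectrum $A_\bullet/p$. By Lemma 4.1, it induces $f_A$ on A/p and $f_L=v^N\otimes1$ on each layer. The cofibre of $f_L$ has (V/v)-length at most N.

The cofibres of $f^t$ on $A_s/p$, for 0 ≤ s ≤ ℓ and 0 ≤ t ≤ k, suitably suspended, form a bifiltration of the cofibre of $f_A^k$. Its bigraded pieces are shifts of cofibres of maps $f_L$. The total filtration has k+ℓ−1 layers, each a direct sum of such pieces. Now (L1) gives the bound. ∎

**Proof of Theorem C.** Choose a power N of p with 3ℓ ≤ N < 3pℓ. Put E = End(X/p). Then p = 0 in $\pi_0E$. By Proposition 5.2, $f_X$ satisfies the hypotheses of Lemma 4.2.

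The spectrum X is a retract of $X\otimes S/p^a$, which has a filtration with a layers X/p. So X has E-length at most a. Hence X has a $v_h^{eNp^{a-1}}$-map. Its iterates prove the theorem with C = 3e. ∎

## 6. Height two

Let p ≥ 5, and let $K_j$ be the cofibre of $v_1^j$ on S/p. We use the following published results.

**Ring structures** [O2]. Each $K_j$ has a unital multiplication. If p divides j, it can be taken homotopy commutative and associative.

**Smith's class** [Sm]. Some class in $\pi_{2p^2-2}K_1$ has Hurewicz image $v_2$.

**Vanishing curves.** Let g(d) be the MU-length of $\tau_{\le d}S$. Hopkins and Smith deduced from the nilpotence theorem that g(d) = o(d); a proof is in [Ma, §3].

Burklund–Hahn–Senger [BHS, Theorem 12.2] give an explicit bound. If Y is connective, a class in $\pi_dY$ is zero if its Adams–Novikov filtration exceeds $d/(p^3-p-1)+2p^2-4p+9$.

Take ν greater than this bound, and let Y be the d-fold suspension of the dual of the d-skeleton of $I_{MU}^\nu$. Then $I_{MU}^\nu\to S$ is null on that skeleton, so its composite to the ring $\tau_{\le d}S$ is null. Thus
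$$g(d)\le \frac d{p^3-p-1}+2p^2-4p+10 .$$

Define
$$\lambda(m)=p^m-p^{m-1}+2-g\big((2p^2-2)p^m\big).$$
Since $2p(p^2-1)/(p^3-p-1)<2.02$, this function satisfies both estimates of Theorem A. Also $\lambda(m)\le p^m-p^{m-1}$, because $\alpha_1\neq0$ forces g ≥ 2 in these degrees.

### Proof of Theorem A

*Step 1: the case a = 1.* Let $Q=\mathrm{End}(K_1)\otimes MU$. Let $x\in\pi_*Q$ be the image of Smith's class under the unital maps $K_1\to\mathrm{End}(K_1)\to Q$. It has Hurewicz image $v_2$.

In Q⊗Q, the class coming from either copy of $\mathrm{End}(K_1)$ equals the class $v_2$ coming from the first copy of MU. So x⊗1 = 1⊗x.

Put $d=(2p^2-2)p^m$ and $r=p^m-p^{m-1}+1$. Proposition 3.1 gives a class in $\pi_d(S/I^r\otimes S/p)$ with Hurewicz image $v_2^{p^m}$.

The spectrum $K_j$ has $K_1$-length at most j. By (L2), $U=K_j\otimes\tau_{\le d}S$ has Q-length at most j+g(d)−1 ≤ r. It is killed by p. By (L3), our class maps to a class in $\pi_dU$ with the same Hurewicz image.

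The map $K_j\to U$ is an isomorphism on $\pi_d$ and on $MU_d$. So some $z\in\pi_dK_j$ has Hurewicz image $v_2^{p^m}$. Multiplication by z is a $v_2^{p^m}$-map f of $K_j$.

From now on a ≥ 2, so p divides j. Write $K=K_j$.

*Step 2: $(f\otimes1-1\otimes f)^3=0$.* The map S/p → K is multiplicative, because maps S/p⊗S/p → K are determined by $H_0$.

The graded commutative ring $K_*(S/p)$ is free over $K_*$ on 1 and a class $\tau_0$ of degree 1. Write $1\otimes v_1=b_0+b_1\tau_0$, where $b_0\in\pi_qK=\mathbb F_pv_1$. Since p divides j, we get $(1\otimes v_1)^j=b_0^j=0$.

Hence $K_*K$ is free over $K_*$ on classes $1,\tau_0,\tau_1,\sigma$ of degrees 0, 1, jq+1, jq+2. These map to a basis of $H_*(K;\mathbb F_p)$. There the Bockstein of $\tau_0\tau_1$ is a nonzero multiple of $\tau_1$. So we may take $\sigma=\tau_0\tau_1$.

After subtracting elements of $K_*$, we may assume that $\tau_0$ and $\tau_1$ lie in the kernel of the multiplication $K_*K\to K_*$. That kernel is then the ideal $(\tau_0,\tau_1)$. Its cube is zero, since both generators have odd degree.

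The kernel contains z⊗1 − 1⊗z, and f⊗1 − 1⊗f is multiplication by this class. This proves Step 2.

*Step 3: a Moore spectrum of K-length at most a.* Since $\pi_iS=0$ for 0 < i < 7, maps from complexes of dimension at most 3 into $S/p^b$ or $\Sigma S/p$ are classified by ordinary cohomology. It follows that the $S/p^b$ are homotopy commutative and associative, the reductions are multiplicative, and the Bocksteins $S/p^b\to\Sigma S/p$ are derivations.

So the p-th power of an even class of $S/p^b$ lifts to $S/p^{b+1}$. Since $p^{a-1}\mid j$, the class $v_1^j$ lifts to some $w\in\pi_{jq}(S/p^a)$. The primitives of $BP_{jq}/p^a$ are the multiples of $v_1^j$ [MRW]. We may therefore assume that w has Hurewicz image $v_1^j$.

For b ≤ a, let $\mu_b:S/p^a\otimes S/p^b\to S/p^b$ be the map that is multiplication on $H_0$. The maps $\mu_b$ and $\mu_{b-1}$ commute with reduction up to homotopy. The induced map on the fibre S/p is $\mu_1$, as one checks on $H_0$.

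Let $M_b$ be the cofibre of $\mu_b(w\otimes1)$. We obtain $M_1=K$ and cofibre sequences $K\to M_b\to M_{b-1}$. Thus $M_a$ has K-length at most a, and $BP_*M_a=BP_*/(p^a,v_1^j)$.

By Step 2, Lemma 4.2 applies with E = End(K). It gives the required $v_2^{p^{m+a-1}}$-map of $M_a$.

*Step 4: permanent cycles.* For any a ≥ 1, restrict the s-th iterate of the self-map to the bottom cell and project to the top cell. By the geometric boundary theorem [Ra, 2.3.4], the class in Ext² determined by
$$v_2^{sp^{m+a-1}}/(p^av_1^j)\in BP_*/(p^\infty,v_1^\infty)\tag{1}$$
is a permanent cycle. For a = 1 this class is $\beta_{sp^m/j}$, by (2) below. ∎

### Proof of Theorem B

In [MRW], the generator $\beta_{sp^n/j,i+1}$ is the class determined by $x_n^s/(p^{i+1}v_1^j)$. Here the elements $x_t\in v_2^{-1}BP_*$ satisfy $x_0=v_2$ and $x_t\equiv x_{t-1}^p \bmod v_1^{p^t-1}$. By induction,
$$x_t\equiv v_2^{p^t}\pmod{(p,\ v_1^{p^t-p^{t-1}})}\qquad(t\ge1).\tag{2}$$

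Generators with i = 0 are killed by p. So assume i ≥ 1, and put t = n−i. Since $p^i\mid j\le a_t$, we have t ≥ i.

Work modulo $v_1^j$. Then $x_n=x_{t+1}^{p^{i-1}}$, and $x_{t+1}\equiv v_2^{p^{t+1}} \bmod p$ by (2). Hence $x_n\equiv v_2^{p^n}\bmod p^i$. So $p\,\beta_{sp^n/j,i+1}$ is the class (1) with a = i and m = t+1.

If t = 1, this class is $\beta_{sp^2/p}$, which survives by [O1]. For t ≥ 2 it survives whenever $a_t\le\lambda(t+1)$. For p ≥ 7 and t ≥ 2 we have
$$\lambda(t+1)\ge(p-5.02)p^t>a_t .$$
This proves the theorem for p ≥ 7.

For p = 5 and m ≥ 4 we have $\lambda(m)\ge1.98\cdot5^{m-1}-38>a_{m-1}$. If 25 times a generator is nonzero, then i ≥ 2. That multiple is the class (1) with a = i−1 and m = t+2 ≥ 4, so it survives. ∎

## 7. The size of the stable stems

We construct complexes with a bounded number of cells and many spherical classes. Put $V_1=S/p$ and $V_{h+1}=V_h/w_h$, where $w_h$ is a $v_h^{e_h}$-map as in Lemma 5.1.

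**Proposition 7.1.** *For each h ≥ 1 there are constants c, C > 0 with the following property. For every large integer T there exist a finite spectrum Z, an ideal $\mathfrak a=(p,v_1^{L_1},\dots,v_{h-1}^{L_{h-1}})$ with all $L_i\le CT$, and a set $\mathcal M$ of monomials in $v_1,\dots,v_h$ lying outside $\mathfrak a$, such that:*

- *(a) Z is connective, has at most $8^h$ cells, is killed by p, and has $V_h$-length at most T.*
- *(b) $BP_*Z$ has a finite filtration by submodules whose quotients are shifts of $BP_*/\mathfrak a$, and whose first term is $BP_*/\mathfrak a$ itself.*
- *(c) Every member of $\mathcal M$, viewed in $BP_*/\mathfrak a\subset BP_*Z$, is spherical.*
- *(d) For every U ≥ CT, at least $cU(\log T)^{h-1}$ members of $\mathcal M$ have $v_h$-exponent less than U.*

*Proof.* For h = 1, take Z = S/p and the powers of $v_1$.

Assume the result for h, and write $e=e_h$ and $e'=e_{h+1}$. Given a large integer T′, put $T=\lfloor T'^{1/4}\rfloor$, and take Z, $\mathfrak a$, $\mathcal M$ for this T. Choose a power N of p with 3T ≤ N < 3pT.

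Proposition 5.2 gives a $v_h^{eN}$-map F of Z/p. Let $X_k$ be the cofibre of $F^k$. Let K be the largest power of p with 2KN ≤ T′, and set
$$Z'=X_K/p,\qquad \mathfrak a'=\mathfrak a+(v_h^{eNK}).$$

Call a power k of p *admissible* if T ≤ k ≤ K. Since $K/T\ge T'^{1/2}/(6p^2)$, the number of admissible k is at least a positive constant times log T′.

By Proposition 5.2(3), for admissible k the spectrum $X_k$ has $V_{h+1}$-length at most 2kN ≤ T′. This gives (a) for Z′. Property (b) passes to Z/p, then to $X_k$, then to $X_k/p$. Indeed, p acts as zero on each BP-homology, and $v_h$ acts injectively on $BP_*/\mathfrak a$.

For admissible k, apply Proposition 5.2 to $X_k$ and $V_{h+1}$. Since $p^2kN\ge3\cdot2kN$, we obtain a $v_{h+1}^{e'p^2kN}$-map $G_k$ of $X_k/p$.

Take $\mu\in\mathcal M$ with $v_h$-exponent less than eNk, and take s ≥ 1 prime to p. Map a homotopy class realizing μ into $X_k/p$, and apply $G_k^s$. Then apply the map from a suspension of $X_k/p$ to $X_K/p$ induced by $F^{K-k}$. The result has Hurewicz image
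$$\mu\cdot v_h^{eN(K-k)}\cdot v_{h+1}^{se'p^2kN}.$$

These monomials lie outside $\mathfrak a'$. They are distinct for distinct triples (k, s, μ), because the exponent of $v_{h+1}$ determines k and s. Let $\mathcal M'$ be the set of them. Then (c) holds.

For (d), let $U\ge2e'p^2T'$, and fix an admissible k. At least $U/(3e'p^2kN)$ values of s give a $v_{h+1}$-exponent below U. Since $eNk\ge T^2\ge CT$, there are at least $c\,eNk(\log T)^{h-1}$ choices of μ. So this k contributes at least
$$\frac{ce}{3e'p^2}\,U(\log T)^{h-1}$$
monomials. The bound is independent of k, and this is where linearity of the period is essential. Summing over admissible k gives (d) for h+1. ∎

**Proof of Theorem D.** Take U = CT in Proposition 7.1. The monomials counted in (d) have degree at most C′T, for a constant C′. They are linearly independent in the $\mathbb F_p$-vector space $BP_*Z$.

Write rk for the minimal number of generators of a finitely generated $\mathbb Z_{(p)}$-module. It is subadditive in exact sequences. By (a), (c) and induction over the cells of Z,
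$$cCT(\log T)^{h-1}\le\sum_{d\le C'T}\mathrm{rk}\,\pi_dZ\le 8^h\sum_{d\le C'T}\mathrm{rk}\,\pi_dS .$$
This holds for every h and all large T, which proves the theorem. ∎
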